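\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}

\title{Longest Increasing Subsequences\\ under Long Range Dependence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ulam's problem is solved for a class of long memory time series that contains fractional Gaussian noise, its square, and stochastic volatility models. The length of the longest increasing subsequence of $n$ observations is shown to be $2\sqrt n$, plus a Tracy--Widom term of order $n^{1/6}$, plus an explicit weighted partial sum that carries the long memory, up to an error smaller than the leading fluctuation. This gives a sharp phase transition. For fractional Gaussian noise with Hurst index $H\in(1/2,1)$, the Baik--Deift--Johansson theorem holds if and only if $H<2/3$. For $H>2/3$ the fluctuations are Gaussian of order $n^{H-1/2}$, and at $H=2/3$ the limit is the sum of independent Tracy--Widom and Gaussian variables. For nonlinear models the Gaussian variable is replaced by an integral with respect to a Hermite process. The proof maps the sample onto a Poisson process by means of its compensator and bounds the resulting distortion by two area-preserving shears.
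\end{abstract}

\noindent{\it Keywords:} longest increasing subsequence; long memory; Tracy--Widom distribution; Hermite process; random time change

\section{Introduction}

The length $L_n$ of the longest increasing subsequence of $X_1,\dots,X_n$ is a classical measure of monotone structure in data. For i.i.d.\ observations with a continuous distribution, the theorem of Baik, Deift and Johansson \cite{BDJ} states that
\begin{equation}\label{eq:BDJ}
n^{-1/6}(L_n-2\sqrt n)\Rightarrow\chi ,
\end{equation}
where $\chi$ has the GUE Tracy--Widom distribution function $F_2$. Many time series, however, have correlations that decay like a small power of the lag. We determine how much of this dependence \eqref{eq:BDJ} tolerates, and what takes its place when it fails.

We consider observations
\begin{equation}\label{eq:model}
X_j=G(Y_j,\varepsilon_j),\qquad Y_j=\sum_{k\ge0}c_k\eta_{j-k},
\end{equation}
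where
\begin{itemize}
\item $\{\eta_j\}$ are i.i.d.\ standard normal, $c_0\ne0$ and $\sum_k c_k^2=1$;
\item $\gamma(k)=\Cov(Y_0,Y_k)$ is regularly varying at infinity with index $-D$, $D\in(0,1)$;
\item $\{\varepsilon_j\}$ is an i.i.d.\ sequence independent of $\{\eta_j\}$;
\item $G$ is measurable and $X_0$ has a continuous distribution function $F$.
\end{itemize}
The function $G$ need not depend on its second argument. Put $U_j=F(X_j)$, and let $\pi_u(h)=\E(h(Y_0)\mid U_0=u)$ for $u\in(0,1)$. We write $\partial$ for the derivative in $u$, and
\[
v=v(u)=\min(u,1-u),\qquad \|h\|_\kappa=\max_{l\le2}\sup_y e^{-\kappa y^2/2}|h^{(l)}(y)| .
\]
We assume that the conditional law $\pi_u$ has a version that is smooth in the following sense.
\begin{itemize}
\item[(S)] For all $0<\kappa<\kappa'<1/2$ there is $C$ such that, if $h\in C^2(\R)$ and $\|h\|_\kappa<\infty$, then $u\mapsto\pi_u(h)$ is $C^2$ on $(0,1)$ and
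\[
|\partial^i\pi_u(h)|\le C\|h\|_\kappa\, v^{-i-\kappa'},\qquad i=0,1,2 .
\]
\end{itemize}
Condition (S) concerns only the one-dimensional law of $(Y_0,X_0)$. It holds for $X_j=Y_j$, for $X_j=Y_j^2$, and for the other standard models of Section \ref{sec:examples}. These assumptions are in force throughout.

\subsection{Increasing subsequences of dependent data}

Ulam's question about the growth of $L_n$ was taken up by Hammersley \cite{Ham}. For i.i.d.\ data, the limit $L_n/\sqrt n\to2$ is due to Logan and Shepp \cite{LS} and to Vershik and Kerov \cite{VK}. Deuschel and Zeitouni \cite{DZ} found the first order for independent points with a non-uniform planar density. Kammoun \cite{Kam} extended \eqref{eq:BDJ} to conjugation invariant permutations with few cycles.

Less is known for time series. For Markov chains on a finite alphabet, $L_n$ grows linearly and its fluctuations are Brownian functionals; see Kuperberg \cite{Kup}, Houdr\'e and Litherland \cite{HL}, and Houdr\'e and Kidonakis \cite{HK}. For random walks, Angel, Balka and Peres \cite{ABP} determined the growth exponent in the finite variance case. The work closest to our setting is that of Iwao, Nakamura and Nakano \cite{INN}, who prove $\E L_n/\sqrt n\to2$ for orbits of dyadic-type interval maps. That is a first order result for sequences with short memory. We know of no earlier limit theorem for $L_n$, even at first order, for a long memory sequence with a continuous marginal distribution.

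\subsection{Increasing subsequences under long memory}

Let $m$ be the Hermite rank of the model, defined in Section \ref{sec:hermite}. We prove that $L_n/\sqrt n\to2$ in probability for every $D$, and that the fluctuations fall into three regimes.
\begin{itemize}
\item[A:] If $mD>2/3$, then \eqref{eq:BDJ} holds unchanged. This range includes sequences whose partial sums have non-Brownian limits.
\item[B:] If $mD<2/3$, the fluctuations have order $n^{(1-mD)/2}$ up to a slowly varying factor. The limit is an integral with respect to a Hermite process of order $m$.
\item[C:] If $\gamma(k)^m$ is asymptotic to a constant times $k^{-2/3}$, both terms survive and they are independent in the limit.
\end{itemize}
A transition of the same form occurs for the extreme eigenvalues of sparse random graphs \cite{HLY}.

The starting point of the proof is the separation of a two-parameter empirical process into a martingale and a compensator that carries the long memory. This technique is used by Wu \cite{Wu} for linear processes and by Betken and Kulik \cite{BK} for stochastic volatility. In our problem the martingale cannot be discarded, since it produces the Tracy--Widom term. We instead use the compensator as a clock, one for each level $u$. By the time change theorem \cite{Mey,Pap,VS}, the sample then becomes an exact planar Poisson process. The clocks at different levels disagree, so this map does not preserve increasing subsequences. The main step is to show that near the diagonal the disagreement lies between two almost equal shears, which can be chosen independently of the Poisson process. A shear of relative size $n^{-mD/2}$ changes $L_n$ by about $n^{1/2-mD/2}$. Comparison with $n^{1/6}$ explains the threshold.

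Section \ref{sec:prel} contains preliminaries. The results are stated and proved in Section \ref{sec:main}, and condition (S) is verified for specific models in Section \ref{sec:examples}. The proofs of four technical lemmas are given in the supplementary material at the end of the paper.

\section{Preliminaries}\label{sec:prel}

We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable and $\varphi$ for the standard normal density. The symbol $n^{o(1)}$ stands for a factor that is $O(n^\nu)$ for every $\nu>0$, uniformly in the other variables. An event holds w.h.p.\ if its probability tends to one.

\subsection{Hermite expansions}\label{sec:hermite}

Let $H_q$ be the $q$-th Hermite polynomial, with $\E H_q(Y_0)^2=q!$, and define
\[
J_q(u)=\pi_u(H_q),\qquad m=\min\{q\ge1:J_q\not\equiv0\},\qquad J=J_m/m!\,.
\]
Thus $m$ is the Hermite rank of the class of indicators $1_{\{X_0\le x\}}$, as in \cite{DT}. If there is no such $q$, Lemma \ref{lem:density} shows that the $X_j$ are independent, and we exclude this case. Write
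\[
Y_j=\rho W_j+c_0\eta_j,\qquad \rho=(1-c_0^2)^{1/2}\in(0,1),
\]
so that $W_j$ is standard normal and is determined by $\{\eta_l,l<j\}$.

\begin{lemma}\label{lem:density}
Let $i\in\{0,1,2\}$.
\begin{enumerate}
\item If $s\in(0,1)$ and $\vartheta>2s/(1+s)$, then
$\sum_{q\ge0}s^q(\partial^iJ_q(u))^2/q!\le Cv^{-2i-\vartheta}$.
In particular, $|\partial^iJ(u)|\le C_\nu v^{-i-\nu}$ for every $\nu>0$.
\item Given $\{(\eta_l,\varepsilon_l),l<j\}$, the variable $U_j$ has a positive $C^2$ density $f_j$ on $(0,1)$. Pointwise and in $L^2$,
\[
\partial^if_j(u)=\sum_{q\ge0}\frac{\rho^q}{q!}\,\partial^iJ_q(u)H_q(W_j).
\]
\item $\E|\partial f_j(u)|\le C_\nu v^{-1-\nu}$ for every $\nu>0$.
\end{enumerate}
\end{lemma}

The proof is in Section \ref{sec:S1}. By part 2 the $U_j$ are almost surely distinct, so they have the same increasing subsequences as the $X_j$. Define
\[
S_k=\sum_{j=1}^kH_m(Y_j),\qquad d_n^2=\Var S_n,\qquad T_n=\sum_{j=1}^{n-1}J(j/n)H_m(Y_j).
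\]
Since $\Cov(H_m(Y_0),H_m(Y_k))=m!\,\gamma(k)^m$, any weights $g_j$ on a block of $l$ consecutive indices satisfy
\begin{equation}\label{eq:weights}
\Var\Big(\sum_jg_jH_m(Y_j)\Big)\le m!\sum_jg_j^2\sum_{|k|<l}|\gamma(k)|^m .
\end{equation}
If $mD\ge1$, this shows that $d_n$ and $\|T_n\|_2$ are at most $n^{1/2+o(1)}$.

If $mD<1$, then $d_n$ is regularly varying with index $H=1-mD/2$. By the non-central limit theorem \cite{DM,Taq}, the finite-dimensional distributions of $S_{\lfloor nt\rfloor}/d_n$ converge to those of the Hermite process $Z_m$ with $\Var Z_m(t)=t^{2H}$. The process $Z_1$ is fractional Brownian motion and $Z_2$ is the Rosenblatt process. The integral with respect to $Z_m$ extends by continuity from step functions to $L^2(0,1)$; see \cite{MT}. We put
\[
\Xi=\int_0^1J\,dZ_m,\qquad \Var\Xi=H(2H-1)\int_0^1\!\!\int_0^1J(s)J(t)|s-t|^{2H-2}\,ds\,dt .
\]
This variance is positive, because $J\not\equiv0$ and the kernel has a positive Fourier transform.

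\begin{lemma}\label{lem:T}
If $mD<1$, then $\|T_n\|_2=O(d_n)$ and $T_n/d_n\Rightarrow\Xi$.
\end{lemma}

\begin{proof}
With a step function $g$ in place of $J$, the convergence is the non-central limit theorem. By Karamata's theorem, $\sum_{|k|<n}|\gamma(k)|^m\le Cd_n^2/n$. So by \eqref{eq:weights}, replacing $J$ by $g$ changes $T_n/d_n$ by a variable with variance at most $Cn^{-1}\sum_{j<n}(J-g)^2(j/n)$. As $J$ is continuous and $|J|\le Cv^{-1/4}$, this bound converges to $C\int(J-g)^2$. Let $g\to J$ in $L^2$.
\end{proof}

\subsection{Poisson processes}

A \emph{chain} is a finite subset of the plane that is totally ordered in the coordinatewise order. Let $N(\mu)$ be the size of the largest chain of a homogeneous Poisson process in an axis-parallel rectangle that contains $\mu$ points on average. Theorems 1.1 and 1.2 of \cite{BDJ} give \eqref{eq:BDJ} for uniform permutations, with convergence of all moments. Conditioning on the number of points, we obtain, as $\mu\to\infty$ and for every $p\ge1$,
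\begin{equation}\label{eq:Poisson}
\mu^{-1/6}(N(\mu)-2\sqrt\mu)\Rightarrow\chi,\qquad \|N(\mu)-2\sqrt\mu\|_p\le C_p(1+\mu)^{1/6}.
\end{equation}
The second bound holds for all $\mu\ge0$.

The next lemma is a form of the time change theorem for marked point processes \cite{Mey,Pap,VS}. We include its short proof, since we need the independence statement.

\begin{lemma}\label{lem:clock}
Let $(\mathcal G_j)_{j\ge0}$ be a filtration and let $f_j$ be a positive $\mathcal G_{j-1}$-measurable density on $(0,1)$. Suppose that $(\omega_j,V_j)$ is $\mathcal G_j$-measurable and has density $e^{-t}f_j(u)$ on $(0,\infty)\times(0,1)$, given $\mathcal G_{j-1}$. Put $\Lambda_k(u)=\sum_{j\le k}\omega_jf_j(u)$, and suppose that $\Lambda_k(u)\to\infty$ almost surely for each $u$. Then $\{(\Lambda_j(V_j),V_j),j\ge1\}$ is a unit Poisson process on $(0,\infty)\times(0,1)$, independent of $\mathcal G_0$.
\end{lemma}

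\begin{proof}
Let $g\ge0$ be measurable with bounded support, and put
\[
\Psi_j(t)=\int_0^1\int_{\Lambda_{j-1}(u)}^{\Lambda_{j-1}(u)+tf_j(u)}\big(1-e^{-g(s,u)}\big)\,ds\,du .
\]
Then
\[
\E\big(e^{\Psi_j(\omega_j)-g(\Lambda_j(V_j),V_j)}\mid\mathcal G_{j-1}\big)=\int_0^\infty e^{-t+\Psi_j(t)}(1-\Psi_j'(t))\,dt=1 .
\]
The products of these exponentials form a martingale. It is bounded, because $\sum_{j\le k}\Psi_j(\omega_j)$ increases to the constant $\iint(1-e^{-g})$. Passing to the limit gives
\[
\E\Big(\exp\Big\{-\sum_jg(\Lambda_j(V_j),V_j)\Big\}\Bigm|\mathcal G_0\Big)=\exp\Big\{-\iint(1-e^{-g})\Big\},
\]
which is the Laplace functional of the Poisson process.
\end{proof}

\section{Ulam's problem}\label{sec:main}

\subsection{Limit theorems}

Our main result identifies $n^{-1/2}T_n$ as the contribution of the long memory to $L_n$.

\begin{theorem}\label{thm:main}
Assume that $\{X_j\}$ follows the model \eqref{eq:model} and that (S) holds.
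\begin{enumerate}
\item If $mD\ge2/3$, then
\[
\chi_n:=n^{-1/6}\big(L_n-2\sqrt n-n^{-1/2}T_n\big)\Rightarrow\chi .
\]
If also $mD<1$, then $(\chi_n,T_n/d_n)\Rightarrow(\chi,\Xi)$ with $\chi$ and $\Xi$ independent.
\item If $mD<2/3$, then for some $\nu>0$,
\[
L_n=2\sqrt n+n^{-1/2}T_n+O_P\big(n^{(1-mD)/2-\nu}\big).
\]
\end{enumerate}
\end{theorem}

The proof is in Section \ref{sec:proof}. We first deduce the limit law of $L_n$.

\begin{corollary}\label{cor:main}
Under the assumptions of Theorem \ref{thm:main}, $L_n/\sqrt n\to2$ in probability, and the following hold.
\begin{enumerate}
\item If $d_n/n^{2/3}\to0$, in particular if $mD>2/3$, then $n^{-1/6}(L_n-2\sqrt n)\Rightarrow\chi$.
\item If $d_n/n^{2/3}\to\sigma\in(0,\infty)$, then $n^{-1/6}(L_n-2\sqrt n)\Rightarrow\chi+\sigma\Xi$ with independent summands.
\item If $d_n/n^{2/3}\to\infty$, in particular if $mD<2/3$, then $\sqrt n\,d_n^{-1}(L_n-2\sqrt n)\Rightarrow\Xi$.
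\end{enumerate}
Consequently, \eqref{eq:BDJ} holds if and only if $d_n=o(n^{2/3})$.
\end{corollary}

\begin{proof}
For $mD\ge1$, use part 1 of the theorem and $\|T_n\|_2\le n^{1/2+o(1)}$. For $2/3\le mD<1$, write
\[
n^{-1/6}(L_n-2\sqrt n)=\chi_n+(d_n/n^{2/3})\,T_n/d_n .
\]
For $mD<2/3$, the error in part 2 is $o_P(d_n/\sqrt n)$, and Lemma \ref{lem:T} applies. These arguments also work along subsequences. Since $\Var\Xi>0$, the limits in cases 2 and 3 are incompatible with \eqref{eq:BDJ}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Put $\beta=\min(1/3,mD/2)$ and fix $\theta$ with $2\rho^2/(1+\rho^2)<\theta<1$. Choose $\delta>0$ so small that
\begin{equation}\label{eq:delta}
10\delta\le\min(D/2,\beta/24),\qquad(\beta+10\delta)(2+\theta)\le1 .
\end{equation}
We use the scales
\[
a=n^{-\beta-10\delta}\ \ll\ r=n^{-\beta-5\delta}\ \ll\ b_0=n^{-\beta+\delta/2}\ \ll\ b=n^{-\beta+\delta}\ \ll\ w^2,\qquad w=n^{-\beta/4}.
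\]
Here $a$ is a cutoff for extreme observations, $r$ and $b_0$ bound a fine and a crude approximation of the compensator, and $w$ is the width of a strip around the diagonal. Set
\[
I=[a,1-a],\qquad \Delta_n=n^{1/2-\beta-3\delta}.
\]
Note that $\int_Idu/v\le\log n$, that $b_0\log n=o(b)$, and that $b\sqrt n\ge n^{1/6+\delta}$.

\paragraph{Martingale part.}
For each $n$ we construct the innovations $\zeta_j=(\eta_j,\varepsilon_j)$ in a particular way. Take independent copies $\tilde\zeta_j$, $j\in\mathbb Z$, and $\zeta_j^*$, $j\ge1$, of $\zeta_0$, and independent standard exponential variables $\omega_j$, $j\ge1$. Define
\[
\mathcal F_j=\sigma(\tilde\zeta_l,\ l\le j;\ \zeta^*_l,\omega_l,\ 1\le l\le j),\qquad \mathcal G_j=\mathcal F_j\vee\sigma(\tilde\zeta_l,\ l\in\mathbb Z).
\]
For $j\le0$ let $\zeta_j=\tilde\zeta_j$. For $j\ge1$, once the earlier innovations and hence $W_j$ are defined, put
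\[
\phi_j(\eta,\varepsilon)=F\big(G(\rho W_j+c_0\eta,\varepsilon)\big),\qquad \mathcal D_j=\{\zeta:|\phi_j(\zeta)-j/n|\le w\}.
\]
Let $O_j$ be the event that at least one of $\tilde\zeta_j,\zeta_j^*$ lies in $\mathcal D_j$. We set
\[
\zeta_j=\zeta_j^*\ \text{ on }O_j,\qquad\zeta_j=\tilde\zeta_j\ \text{ otherwise}.
\]
Given $\mathcal F_{j-1}$, the event $O_j$ is symmetric in $(\tilde\zeta_j,\zeta_j^*)$. Exchanging the two variables on $O_j$ therefore preserves their joint law. Hence $\zeta_j$ has the correct law and is independent of $\mathcal F_{j-1}\vee\sigma(\omega_j)$. So the $\zeta_j$ are i.i.d., and we use them to generate $Y_j$ and $U_j=\phi_j(\zeta_j)$.

Let $V_j=\phi_j(\zeta_j^*)$. The construction and the uniformity of $U_j$ give
\begin{equation}\label{eq:swap}
U_j=V_j\quad\text{if }|U_j-j/n|\le w\text{ or }|V_j-j/n|\le w,\qquad P(O_j)\le4w .
\end{equation}
A tilde marks quantities generated by $\{\tilde\zeta_j\}$, such as $\tilde S_k$ and $\tilde T_n$. They are $\mathcal G_0$-measurable, and the next lemma shows that they are close to the original ones.

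\begin{lemma}\label{lem:chaos}
If $Q$ belongs to the sum of the Wiener chaoses of order at most $q$, then
$\|Q(\eta)-Q(\tilde\eta)\|_2\le C_qw^{1/4}\|Q(\eta)\|_2$.
\end{lemma}

\begin{proof}
We use induction on $q$, the case $q=0$ being trivial. By density we may assume that $Q$ is a polynomial. Grouping its Hermite expansion by the last variable gives
\[
Q(\eta)=\E Q+\sum_j\sum_{l=1}^qH_l(\eta_j)Q_{j,l}(\eta),\qquad\Var Q=\sum_{j,l}l!\,\|Q_{j,l}\|_2^2 .
\]
Here $Q_{j,l}$ has degree less than $q$ and involves only indices smaller than $j$. Thus $Q(\eta)-Q(\tilde\eta)$ is the sum over $j\ge1$ of the $(\mathcal F_j)$-martingale differences
\[
\sum_{l=1}^q\Big\{1_{O_j}\big(H_l(\eta_j)-H_l(\tilde\eta_j)\big)Q_{j,l}(\eta)+H_l(\tilde\eta_j)\big(Q_{j,l}(\eta)-Q_{j,l}(\tilde\eta)\big)\Big\}.
\]
The first term in braces has $L^2$ norm at most $CP(O_j)^{1/4}\|Q_{j,l}\|_8$ by H\"older's inequality. By Gaussian hypercontractivity, this is at most $Cw^{1/4}\|Q_{j,l}\|_2$. The second term satisfies the same bound, by independence and the induction hypothesis. Now sum the squares.
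\end{proof}

Define the normalized compensator and two point processes by
\[
A_k(u)=\frac1n\sum_{j=1}^k\omega_jf_j(u),\qquad \Pi=\{(A_j(U_j),U_j)\}_{j\ge1},\qquad\Pi^*=\{(A_j(V_j),V_j)\}_{j\ge1}.
\]
The function $A_k(u)$ is strictly increasing in $k$, and it tends to infinity by the ergodic theorem. The pair $(\omega_j,U_j)$ has density $e^{-t}f_j(u)$ given $\mathcal F_{j-1}$. The pair $(\omega_j,V_j)$ has the same density given the larger field $\mathcal G_{j-1}$. By Lemma \ref{lem:clock}, both $\Pi$ and $\Pi^*$ are Poisson processes of intensity $n$, and \emph{$\Pi^*$ is independent of $\mathcal G_0$}. We extend both to $\R\times(0,1)$ by adding independent Poisson points with negative first coordinate.

\paragraph{Long memory part.}
Define the $\mathcal G_0$-measurable quantities
\[
z(u)=\tilde S_{\lfloor nu\rfloor}/n,\qquad\tau=J(1-a)z(1-a)-\int_Iz(u)\,\partial J(u)\,du .
\]

\begin{lemma}\label{lem:comp}
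W.h.p., for all $0\le k\le n$ and $u\in I$,
\begin{equation}\label{eq:crude}
|A_k(u)-k/n|+v|\partial A_k(u)|\le b_0,\qquad |z(u)J(u)|+v|z(u)\partial J(u)|\le b_0,
\end{equation}
and, whenever $|k/n-u|\le w$,
\begin{equation}\label{eq:fine}
|A_k(u)-k/n-z(u)J(u)|+v|\partial A_k(u)-z(u)\partial J(u)|\le r .
\end{equation}
Moreover, $\tau=T_n/n+O_P(r)$.
\end{lemma}

The proof is in Section \ref{sec:S2}.

\paragraph{Localization.}
Call a planar set \emph{regular} if, for every closed axis-parallel rectangle $R\subset[-1,2]^2$, its chains in $R$ have at most $2\sqrt{n|R|}+b\sqrt n$ points. The following two lemmas are proved in Section \ref{sec:S3}.

\begin{lemma}\label{lem:loc}
A Poisson process of intensity $n$ on $\R\times I$ is regular w.h.p. Moreover, the following holds for large $n$. Let $|x-1|\le b$, and suppose that a regular set has a chain in $[0,x]\times[0,1]$ with at least $2\sqrt n(1-2b)$ points. If $(s,u)\in[0,x]\times[0,1]$ is comparable with every point of this chain, then $|s-u|\le w/2$.
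\end{lemma}

\begin{lemma}\label{lem:edge}
W.h.p., for all $t\in[b,1]$, an increasing subsequence has at most $5n^\delta\sqrt{nat}$ terms in each of the sets
\[
\{1\le j\le nt:\ U_j<a\},\qquad\{n+1-nt\le j\le n:\ U_j>1-a\}.
\]
\end{lemma}

\paragraph{Comparison by shears.}
For a continuous function $\psi$ on $I$, the shear $\Theta_\psi(s,u)=(s-\psi(u),u)$ preserves Lebesgue measure on $\R\times I$. We use
\[
\psi_0(u)=-b_0\int_a^u\frac{dy}{v(y)},\qquad\psi_\pm(u)=\int_a^u\Big(z(y)\partial J(y)\mp\frac r{v(y)}\Big)dy .
\]
Let $\Pi_0=\Theta_{\psi_0}\Pi$ and $\Pi_\pm=\Theta_{\psi_\pm}\Pi^*$, all restricted to $\R\times I$. Then $\Pi_0$ is Poisson of intensity $n$, and so are $\Pi_+$ and $\Pi_-$ conditionally on $\mathcal G_0$. Put $R_\pm=[0,x_\pm]\times I$, where
\[
x_\pm=1+J(1-a)z(1-a)\pm r-\psi_\pm(1-a)=1+\tau\pm r\Big(1+\int_I\frac{du}{v}\Big).
\]
On the event of Lemma \ref{lem:comp}, the quantities $\sup|\psi_0|$, $\sup|\psi_\pm|$ and $|x_\pm-1|$ are $o(b)$. On the same event, \eqref{eq:fine} gives
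\begin{equation}\label{eq:slopes}
\partial\psi_+(u)\le\partial A_k(u)\le\partial\psi_-(u)\qquad\text{for almost every $u\in I$ with }|k/n-u|\le w,
\end{equation}
and
\begin{equation}\label{eq:ends}
A_n(1-a)-\psi_+(1-a)\le x_+,\qquad A_n(1-a)-\psi_-(1-a)\ge x_- .
\end{equation}
We associate with the index $j$ the point $(A_j(V_j)-\psi_\pm(V_j),V_j)$ of $\Pi_\pm$, provided that $V_j\in I$. A chain or an increasing subsequence is called \emph{long} if it has at least $2\sqrt n(1-b)$ elements.

\begin{proposition}\label{prop:compare}
W.h.p.\ both of the following statements hold.
\begin{enumerate}
\item Every long chain of $\Pi_-$ in $R_-$ is associated with an increasing subsequence of $U_1,\dots,U_n$.
\item Every long increasing subsequence of $U_1,\dots,U_n$, after deletion of at most $\Delta_n$ terms, is associated with a chain of $\Pi_+$ in $R_+$.
\end{enumerate}
\end{proposition}

\begin{proof}
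We take $n$ large and work on the event that the conclusions of Lemmas \ref{lem:comp} and \ref{lem:edge} hold and that $\Pi_0$ and $\Pi_-$ are regular.

\emph{Part 1.} Let $(s_i,u_i)$, $1\le i\le p$, be a long chain, listed in increasing order. Almost surely both coordinates increase strictly. Put $u_{p+1}=u_p$. For $u\in[u_i,u_{i+1}]$ the point $(s_i,u)$ is comparable with the whole chain. Lemma \ref{lem:loc} therefore gives
\begin{equation}\label{eq:stair}
|s_i-u|\le w/2,\qquad u\in[u_i,u_{i+1}].
\end{equation}

We first check that $0\le s_i+\psi_-(u_i)\le A_n(u_i)$. If $u_i>w$, the left inequality follows from $s_i\ge w/2$ and $\psi_-=o(b)$. If $u_i\le w$, then \eqref{eq:slopes} with $k=0$ gives $\psi_-(u_i)\ge0$, and the left inequality follows again. If $u_i<1-w$, the right inequality follows from $s_i\le1-w/2$ and \eqref{eq:crude}. If $u_i\ge1-w$, then $A_n-\psi_-$ is non-increasing on $[u_i,1-a]$ by \eqref{eq:slopes}. In this case \eqref{eq:ends} gives $A_n(u_i)-\psi_-(u_i)\ge x_-\ge s_i$.

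It follows that $(s_i,u_i)$ is associated with an index $j_i\in\{1,\dots,n\}$. By \eqref{eq:crude}, $j_i/n=s_i+o(b)$. So \eqref{eq:stair} gives $|j_i/n-u|\le w$ on $[u_i,u_{i+1}]$. In particular, $U_{j_i}=V_{j_i}=u_i$ by \eqref{eq:swap}. For $i<p$, \eqref{eq:slopes} yields
\[
A_{j_i}(u_{i+1})-\psi_-(u_{i+1})\le A_{j_i}(u_i)-\psi_-(u_i)=s_i<s_{i+1}=A_{j_{i+1}}(u_{i+1})-\psi_-(u_{i+1}).
\]
Hence $j_i<j_{i+1}$, which proves part 1.

\emph{Part 2.} Take a long increasing subsequence. Let $j_1<\dots<j_p$ be the indices of its terms in $I$, and let $u_i=U_{j_i}$. Put $j_0=0$, $u_0=a$ and $u_{p+1}=1-a$. We apply the following observation twice. Suppose that $\psi$ is absolutely continuous with $\psi(a)=0$, and that
\begin{equation}\label{eq:cond}
\partial\psi\le\partial A_{j_i}\quad\text{almost everywhere on }[u_i,u_{i+1}],\qquad0\le i\le p.
\end{equation}
Then the numbers $s_i=A_{j_i}(u_i)-\psi(u_i)$ satisfy
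\begin{equation}\label{eq:chain}
0=s_0<s_1<\dots<s_p\le A_n(1-a)-\psi(1-a).
\end{equation}
Indeed, $s_i\le A_{j_i}(u_{i+1})-\psi(u_{i+1})$ by \eqref{eq:cond}, and $A_k$ increases strictly in $k$.

By \eqref{eq:crude}, condition \eqref{eq:cond} holds for $\psi=\psi_0$. We obtain a chain $(s_i,u_i)$, $1\le i\le p$, of $\Pi_0$ in $[0,x_0]\times I$, where $x_0=1+o(b)$ and $s_i=j_i/n+o(b)$.

Next we bound the number of terms outside $I$. Let $j_-$ be the last index of the subsequence with value below $a$, and $j_-=0$ if there is none. Let $j_+$ be the first index with value above $1-a$, and $j_+=n+1$ if there is none. Put $t=(j_-+n+1-j_+)/n\le1$. Our chain lies in a rectangle of height $1$ and width $1-t+b$, so regularity gives
\[
p\le\sqrt n\,(2-t+2b).
\]
By Lemma \ref{lem:edge} and $n^\delta\sqrt{a/b}\to0$, the number of terms outside $I$ is at most
\[
10n^\delta\sqrt{na\max(t,b)}\le\tfrac12\sqrt n\max(t,b).
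\]
Since the subsequence is long, the last two displays force $t\le8b$. So at most $10n^\delta\sqrt{8nab}\le\Delta_n$ terms lie outside $I$. We delete these terms.

Now $p\ge2\sqrt n(1-2b)$, and Lemma \ref{lem:loc} applies to the chain in $\Pi_0$. For $0\le i\le p$ and $u\in[u_i,u_{i+1}]$, the point $(s_i,u)$ is comparable with this chain. Therefore $|j_i/n-u|\le w$. By \eqref{eq:swap}, $U_{j_i}=V_{j_i}$ for $1\le i\le p$. By \eqref{eq:slopes}, condition \eqref{eq:cond} holds for $\psi=\psi_+$. Then \eqref{eq:chain} and \eqref{eq:ends} show that the associated points form a chain of $\Pi_+$ in $R_+$.
\end{proof}

\paragraph{Conclusion.}
Let $N_\pm$ be the size of the largest chain of $\Pi_\pm$ in $R_\pm$. Given $\mathcal G_0$, it has the law of $N(\mu_\pm)$ with $\mu_\pm=nx_\pm(1-2a)$. We have $\mu_\pm/n=1+o_P(b)$, and Lemma \ref{lem:comp} gives
\begin{equation}\label{eq:centre}
2\sqrt{\mu_\pm}=2\sqrt n+\sqrt n\,\tau+O_P\big(\sqrt n(r\log n+b^2)\big)=2\sqrt n+n^{-1/2}T_n+o_P(\Delta_n).
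\end{equation}
By \eqref{eq:Poisson}, $N_\pm=2\sqrt n+o_P(b\sqrt n)$. So the largest chain in $R_-$ is long w.h.p. Part 1 of Proposition \ref{prop:compare} gives $L_n\ge N_-$. The longest increasing subsequence is then long as well, and part 2 applies. Thus, w.h.p.,
\begin{equation}\label{eq:sandwich}
N_-\le L_n\le N_++\Delta_n .
\end{equation}

If $mD<2/3$, then $\beta=mD/2<1/3$. By \eqref{eq:Poisson}, \eqref{eq:centre} and \eqref{eq:sandwich},
\[
L_n-2\sqrt n-n^{-1/2}T_n=O_P(n^{1/6}+\Delta_n),
\]
which proves part 2 of the theorem.

If $mD\ge2/3$, then $\Delta_n=n^{1/6-3\delta}$. Put $\chi_n^\pm=n^{-1/6}(N_\pm-2\sqrt{\mu_\pm})$. Then
\[
\chi_n^--o_P(1)\le\chi_n\le\chi_n^++o_P(1),
\]
and $P(\chi_n^\pm\le y\mid\mathcal G_0)\to F_2(y)$ in probability for each $y$. As $F_2$ is continuous,
\[
P(\{\chi_n\le y\}\cap B_n)-F_2(y)P(B_n)\to0
\]
for any events $B_n\in\mathcal G_0$. In particular, $\chi_n\Rightarrow\chi$. If $mD<1$, take $B_n=\{\tilde T_n/d_n\le y'\}$. By Lemmas \ref{lem:T} and \ref{lem:chaos}, $\tilde T_n/d_n\Rightarrow\Xi$ and $\|T_n-\tilde T_n\|_2=O(w^{1/4}d_n)$. This gives the joint convergence with independent limits. \qed

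\subsection{Further rows of the Young diagram}

Let $\lambda_{n,1}\ge\lambda_{n,2}\ge\cdots$ be the row lengths of the Robinson--Schensted shape of $X_1,\dots,X_n$, so that $\lambda_{n,1}=L_n$. For i.i.d.\ data, $(n^{-1/6}(\lambda_{n,i}-2\sqrt n))_{i\le k}$ converges in law to the $k$ largest points $(\chi^{(i)})_{i\le k}$ of the Airy point process \cite{BOO,Joh}. To leading order, long memory shifts all of these rows by the same amount.

\begin{corollary}
Fix $k$. Theorem \ref{thm:main} remains true with $(\lambda_{n,i})_{i\le k}$ in place of $L_n$ and $(\chi^{(i)})_{i\le k}$ in place of $\chi$, with the same centering $2\sqrt n+n^{-1/2}T_n$ in every coordinate.
\end{corollary}

\begin{proof}
By Greene's theorem \cite{Gre}, $\lambda_{n,1}+\dots+\lambda_{n,l}$ is the largest total size of $l$ disjoint increasing subsequences. Let $N_\pm^{(l)}$ be the corresponding quantity for chains of $\Pi_\pm$ in $R_\pm$. By the i.i.d.\ result, $N_\pm^{(l)}=2l\sqrt n+o_P(b\sqrt n)$. Each chain in an optimal family for $N_-^{(l)}$ has at most $N_-$ points, so w.h.p.\ all of them are long. Part 1 of Proposition \ref{prop:compare} gives the lower bound in
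\[
N_-^{(l)}\le\lambda_{n,1}+\dots+\lambda_{n,l}\le N_+^{(l)}+l\Delta_n,\qquad l\le k .
\]
Since $L_n=2\sqrt n+o_P(b\sqrt n)$, the members of an optimal family of subsequences are then long too, and part 2 gives the upper bound. After centering, the two bounding vectors have the same conditional limit law given $\mathcal G_0$. We conclude as above, using joint distribution functions.
\end{proof}

\section{Examples}\label{sec:examples}

Both $L_n$ and (S) are unaffected by strictly increasing transformations of the observations. We denote the standard normal distribution function by $\Phi$.

\subsection{Gaussian sequences, with or without noise}\label{sec:noise}

Let $X_j=Y_j+\varepsilon_j$, where $\varepsilon_0$ is either zero or has a log-concave density. Put $K_h(x)=\E[(h\varphi)(x-\varepsilon_0)]$. The density of $X_0$ is $g=K_1$, and
\[
\pi_u(h)=K_h(x)/g(x),\qquad x=F^{-1}(u).
\]
The density $g$ is bounded, positive and log-concave. Hence $u\mapsto g(F^{-1}(u))$ is concave, and so $g(x)\ge cv(u)$.

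For $\kappa<\kappa_1<1/2$ and $l\le2$ we have $|(h\varphi)^{(l)}|\le C\|h\|_\kappa\varphi^{1-\kappa_1}$. Jensen's inequality gives $|K_h^{(l)}|\le C\|h\|_\kappa g^{1-\kappa_1}$. Likewise, $|g^{(l)}|\le C_\nu g^{1-\nu}$ for every $\nu\in(0,1)$. Since $\partial=g^{-1}d/dx$, the quotient rule yields
\[
|\partial^i\pi_u(h)|\le C\|h\|_\kappa\,g^{-i-\kappa_1-2\nu},\qquad i=0,1,2 .
\]
This proves (S). We have $m=1$, because $\Cov(X_0,Y_0)\ne0$.

For $X_j=Y_j$ the weight function is $J=\Phi^{-1}$. Fractional Gaussian noise with Hurst index $H\in(1/2,1)$ has a spectral density bounded away from zero, so it has a representation as in \eqref{eq:model}. Here $D=2-2H$ and $d_n=n^H$. Put
\[
\sigma_H^2=H(2H-1)\int_0^1\!\!\int_0^1\Phi^{-1}(s)\Phi^{-1}(t)|s-t|^{2H-2}\,ds\,dt .
\]
With a standard normal variable $\mathcal N$ independent of $\chi$, Corollary \ref{cor:main} reads
\[
\frac{L_n-2\sqrt n}{n^{\max(1/6,\,H-1/2)}}\ \Rightarrow\
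\begin{cases}
\chi,&1/2<H<2/3,\\
\chi+\sigma_{2/3}\,\mathcal N,&H=2/3,\\
\sigma_H\,\mathcal N,&2/3<H<1.
\end{cases}
\]

\subsection{Squares}

Let $X_j=Y_j^2$, and let $\pi^0_u$ be the conditional law in the model $X_j=Y_j$. Then $\pi_u=\frac12(\pi^0_{(1+u)/2}+\pi^0_{(1-u)/2})$. Since $v((1\pm u)/2)\ge v(u)/2$, condition (S) holds. We have $m=2$ and
\[
J(u)=\tfrac12\big\{\big(\Phi^{-1}((1+u)/2)\big)^2-1\big\}.
\]
The transition is at $D=1/3$, that is, at $H=5/6$ for the underlying fractional Gaussian noise. For stronger memory the limit is an integral with respect to the Rosenblatt process.

\subsection{Stochastic volatility}

Let $X_j=e^{\alpha Y_j}\varepsilon_j$ with $\alpha>0$, as in \cite{BCL}. Suppose that $\varepsilon_0$ has a positive symmetric $C^2$ density $p$ with $p,p',p''$ bounded, and that $\log|\varepsilon_0|$ has a log-concave density. The normal law and all Student laws have these properties.

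The variable $|X_j|$ is an increasing function of $Y_j+\alpha^{-1}\log|\varepsilon_j|$. So absolute and squared returns are covered by Section \ref{sec:noise}; let $\pi_u^{\rm abs}$ be their conditional law. For the returns themselves, symmetry gives $\pi_u=\pi^{\rm abs}_{|2u-1|}$ for $u\ne1/2$. This proves the bounds in (S) for $|2u-1|\ge1/2$. On the remaining range, Bayes' formula gives $\pi_u(h)=K_h(x)/K_1(x)$ at $x=F^{-1}(u)$, where now
\[
K_h(x)=\int h(y)e^{-\alpha y}p(xe^{-\alpha y})\varphi(y)\,dy .
\]
The function $K_h$ and its first two derivatives are continuous and bounded by $C\|h\|_\kappa$. The density $K_1$ is bounded below on compact sets. Hence (S) holds, and $m=1$.

With finite variance noise the returns $X_j$ are uncorrelated. Nevertheless, \eqref{eq:BDJ} fails for $D<2/3$, and $L_n$ is then asymptotically normal.

\subsection{Higher Hermite ranks}

Every rank occurs. Let $g=\phi^{(m)}/\varphi$, where $\phi\ge0$ is a nonzero smooth function with compact support, scaled so that $|g|\le1$. Integration by parts shows that $g(Y_0)$ has mean zero and Hermite rank $m$. Given $Y_j=y$, let $X_j$ have density $1+(2x-1)g(y)$ on $(0,1)$. Then $X_0$ is uniform and
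\[
\pi_u(h)=\E h(Y_0)+(2u-1)\E[(hg)(Y_0)].
\]
So (S) holds, the model has rank $m$, and $J(u)$ is a nonzero multiple of $2u-1$.

\section*{Supplementary Material}

\setcounter{section}{0}
\setcounter{equation}{0}
\renewcommand{\thesection}{S\arabic{section}}
\renewcommand{\theequation}{S.\arabic{equation}}

\section{Proof of Lemma \ref{lem:density}}\label{sec:S1}

Mehler's formula gives, for $s_1\in(0,1)$,
\[
\sum_qs_1^qH_q(y)^2/q!=(1-s_1^2)^{-1/2}\exp\big(s_1y^2/(1+s_1)\big).
\]
Together with $H_q'=qH_{q-1}$, this implies
\begin{equation}\label{eq:Hnorm}
\|H_q\|_\kappa\le C(1+q)\sqrt{q!}\,s_1^{-q/2},\qquad\kappa=s_1/(1+s_1)<1/2 .
\end{equation}

For part 1, choose $s_1>s$ and $\kappa'$ with $\kappa<\kappa'<\min(\vartheta,1)/2$. By (S) and \eqref{eq:Hnorm}, the series is at most $Cv^{-2i-2\kappa'}\sum_q(1+q)^2(s/s_1)^q$. Taking $s$ small gives the bound on $\partial^iJ$.

For part 2, given the past and $W_j=x$, the law of $(Y_j,\varepsilon_j)$ has density
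\[
M(y,x)=\frac{\varphi((y-\rho x)/c_0)}{|c_0|\,\varphi(y)}=\sum_{q\ge0}\frac{\rho^q}{q!}H_q(y)H_q(x)
\]
with respect to its unconditional law. Therefore $f_j(u)=\pi_u(M(\cdot,W_j))>0$. By \eqref{eq:Hnorm} with $s_1>\rho$, the series converges in $\|\cdot\|_\kappa$ for each fixed $x$. Condition (S) then allows termwise differentiation. Convergence in $L^2$ follows from part 1 with $s=\rho^2$.

For part 3, let $g$ be measurable with $|g|\le1$, and put $g_q=\E[g(W_j)H_q(W_j)]$ and
\[
h(y)=\E g(\rho y+c_0\eta_0)=\sum_q\rho^qg_qH_q(y)/q!\,.
\]
As $|g_q|\le\sqrt{q!}$, this series converges in $\|\cdot\|_\kappa$ when $s_1>\rho$. By part 2,
\[
\E[g(W_j)\,\partial f_j(u)]=\partial\pi_u(h).
\]
The functions $h,h',h''$ are bounded by a constant that depends only on $\rho$. So (S), now used with small $\kappa$ and $\kappa'$, bounds the right side by $C_\nu v^{-1-\nu}$. For fixed $u$, take $g(W_j)$ to be the sign of $\partial f_j(u)$. \qed

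\section{Proof of Lemma \ref{lem:comp}}\label{sec:S2}

We use the Rademacher--Menshov inequality in the following form \cite{Ser}. If $\E(\xi_{k+1}+\dots+\xi_{k+l})^2\le Kl$ for all $0\le k<k+l\le N$, then
\begin{equation}\label{eq:RM}
\E\max_{k\le N}(\xi_1+\dots+\xi_k)^2\le KN(\log_24N)^2 .
\end{equation}

\paragraph{Reduction to the leading Hermite term.}
Put
\[
Q_k(u)=A_k(u)-k/n-J(u)S_k/n,\qquad g_j(u)=f_j(u)-1-\rho^mJ(u)H_m(W_j).
\]
Then
\[
nQ_k(u)=\sum_{j\le k}(\omega_j-1)f_j(u)-J(u)\sum_{j\le k}\big(H_m(Y_j)-\rho^mH_m(W_j)\big)+\sum_{j\le k}g_j(u).
\]
Since $\E(H_m(Y_j)\mid\mathcal F_{j-1})=\rho^mH_m(W_j)$, the first two terms are martingales. So are their derivatives of order $i\le2$ in $u$. By Lemma \ref{lem:density} with $s=\rho^2$, the increments have variance at most $Cv^{-2i-\theta}$.

For the third term, let
\[
\hat\gamma(k)=\rho^2\Cov(W_0,W_k)=\gamma(k)-c_0c_k,\qquad k\ge0 .
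\]
We have $|\hat\gamma(k)|\le\rho^2$ and $\hat\gamma(k)\to0$. Because $\sum c_k^2<\infty$ and $m+1\ge2$,
\[
\sum_{k\le n}|\hat\gamma(k)|^{m+1}\le n^{o(1)}\big(1+n^{1-(m+1)D}\big).
\]
The variables $\partial^ig_j(u)$ are centered, and
\[
\Cov\big(\partial^ig_0(u),\partial^ig_k(u)\big)=\sum_{q>m}\hat\gamma(k)^q(\partial^iJ_q(u))^2/q!\,.
\]
For every $k$, this is at most $Cv^{-2i-\theta}$ in absolute value. Given $\nu>0$, choose $s$ with $2s/(1+s)<\nu$. For all but finitely many $k$ we have $|\hat\gamma(k)|\le s$, and then Lemma \ref{lem:density} gives the better bound $C_\nu|\hat\gamma(k)|^{m+1}v^{-2i-\nu}$. On $I$ we have $v\ge a$. So a sum of $l\le n$ consecutive terms $\partial^ig_j(u)$ has variance at most
\[
l\,v^{-2i}n^{o(1)}\big(a^{-\theta}+n^{1-(m+1)D}\big).
\]
The two martingales obey the same bound. By \eqref{eq:RM} and \eqref{eq:delta}, for $u\in I$ and $i\le2$,
\[
\Big\|\max_{k\le n}|\partial^iQ_k(u)|\Big\|_2\le v^{-i}n^{o(1)}\big(n^{-1/2}a^{-\theta/2}+n^{-(m+1)D/2}\big)\le v^{-i}a\,n^{o(1)} .
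\]
Apply the inequality $\sup_I|h|\le|h(1/2)|+\int_I|\partial h|$ to $h=Q_k$ and to $h=v\,\partial Q_k$. Since $\int_Idu/v\le\log n$, we obtain
\begin{equation}\label{eq:Q}
\E\max_{k\le n}\sup_{u\in I}\big(|Q_k(u)|+v|\partial Q_k(u)|\big)\le a\,n^{o(1)} .
\end{equation}

\paragraph{Partial sums.}
We have $mD\ge2\beta$ and $2\beta<1$. By \eqref{eq:weights}, a sum of $l\le n$ consecutive terms $H_m(Y_j)$ has variance at most $l^{2-2\beta}n^{o(1)}$. Hence \eqref{eq:RM} and Lemma \ref{lem:chaos} give
\begin{equation}\label{eq:S}
\Big\|\max_{k\le n}|S_k|\Big\|_2\le n^{1-\beta+o(1)},\qquad\Big\|\max_{k\le n}|S_k-\tilde S_k|\Big\|_2\le w^{1/4}n^{1-\beta+o(1)} .
\end{equation}
The first bound also holds for $\tilde S_k$. Next, divide $\{1,\dots,n\}$ into $O(1/w)$ blocks of length at most $\lceil nw\rceil+1$, and apply \eqref{eq:RM} in each block. This yields
\begin{equation}\label{eq:osc}
\Big\|\max_{k,l\le n,\ |k-l|\le nw+1}|S_k-S_l|\Big\|_2\le w^{-1/2}(nw)^{1-\beta}n^{o(1)}\le w^{1/6}n^{1-\beta+o(1)} .
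\end{equation}
By \eqref{eq:delta}, $w^{1/6}\le n^{-10\delta}$. So \eqref{eq:S} and \eqref{eq:osc} show that the supremum of $|S_k/n-z(u)|$ over $|k/n-u|\le w$ has $L^2$ norm at most $a\,n^{o(1)}$. Also, $\sup_I(|J|+v|\partial J|)\le n^{o(1)}$. Combining these bounds with \eqref{eq:Q} and Markov's inequality proves \eqref{eq:crude} and \eqref{eq:fine}.

\paragraph{The centering.}
Summation by parts gives
\[
n\tau=\sum_{1\le j\le n(1-a)}J\big(\max(a,j/n)\big)H_m(\tilde Y_j).
\]
Thus $n\tau-\tilde T_n$ is a weighted sum over two blocks of length at most $na+1$, with weights bounded by $n^{o(1)}$. By \eqref{eq:weights}, its $L^2$ norm is at most $a^{1-\beta}n^{1-\beta+o(1)}$. By \eqref{eq:weights} and Lemma \ref{lem:chaos}, $\|T_n-\tilde T_n\|_2\le w^{1/4}n^{1-\beta+o(1)}$. Both $a^{1-\beta}$ and $w^{1/4}$ are at most $n^{-10\delta}$. Hence $\tau-T_n/n=O_P(r)$. \qed

\section{Proofs of Lemmas \ref{lem:loc} and \ref{lem:edge}}\label{sec:S3}

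\begin{proof}[Proof of Lemma \ref{lem:loc}]
By monotonicity we may take a Poisson process on the whole plane. Enlarging $R$ to a rectangle with corners in $n^{-1}\mathbb Z^2$ changes $2\sqrt{n|R|}$ by $O(1)$. There are $O(n^4)$ such rectangles. By \eqref{eq:Poisson} and $b\sqrt n\ge n^{1/6+\delta}$, each of them contains a chain of more than $2\sqrt{n|R|}+b\sqrt n/2$ points with probability $O(n^{-p\delta})$, for every $p$. A union bound proves regularity.

For the second claim, the chain is contained in the union of $[0,s]\times[0,u]$ and $[s,x]\times[u,1]$. With $s'=s/x$, regularity bounds its size by
\[
2\sqrt{nx}\Big(\sqrt{s'u}+\sqrt{(1-s')(1-u)}\Big)+2b\sqrt n\ \le\ 2\sqrt{nx}\Big(1-\tfrac12(s'-u)^2\Big)+2b\sqrt n .
\]
The assumed lower bound on the size forces $(s'-u)^2=O(b)$. Hence $|s-u|=O(\sqrt b)=o(w)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:edge}]
With probability at least $1-2/n$, all of $U_1,\dots,U_n$ lie in the interior of $I_0=[n^{-2},1-n^{-2}]$. Let $\bar f_j=\sup_{I_0}f_j$, which is $\mathcal F_{j-1}$-measurable. Since $\E f_j(1/2)=1$, part 3 of Lemma \ref{lem:density} gives
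\[
\E\bar f_j\le1+\int_{I_0}\E|\partial f_j(u)|\,du\le n^{o(1)} .
\]

We treat the first set. Put $\Sigma_j=\bar f_1+\dots+\bar f_j$ and fix $K>0$. For $x\in[n^{-2},a]$, let $\mathcal M_p(j,x)$ be the number of tuples $j<j_1<\dots<j_p\le n$ with
\[
x<U_{j_1}<\dots<U_{j_p}\le a,\qquad\Sigma_{j_p}\le K,
\]
and let $\mathcal M_0(j,x)=1_{\{\Sigma_j\le K\}}$. We claim that, also for $\mathcal F_j$-measurable $x$,
\begin{equation}\label{eq:count}
\E\big(\mathcal M_p(j,x)\mid\mathcal F_j\big)\le1_{\{\Sigma_j\le K\}}\frac{(K-\Sigma_j)^p(a-x)^p}{(p!)^2}.
\end{equation}
This is clear for $p=0$. For the induction step, write
\[
\mathcal M_p(j,x)=\sum_{j<l\le n}1_{\{x<U_l\le a\}}\mathcal M_{p-1}(l,U_l).
\]
Condition the $l$-th term first on $\mathcal F_l$ and then on $\mathcal F_{l-1}$, noting that $\Sigma_l$ is $\mathcal F_{l-1}$-measurable. The claim follows from the two bounds
\begin{align*}
\E\big(1_{\{x<U_l\le a\}}(a-U_l)^{p-1}\mid\mathcal F_{l-1}\big)&\le\bar f_l\,(a-x)^p/p,\\
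\sum_{l>j}\bar f_l\,(K-\Sigma_l)^{p-1}1_{\{\Sigma_l\le K\}}&\le(K-\Sigma_j)_+^p/p .
\end{align*}
The second bound compares a Riemann sum of a non-increasing function with its integral.

Now let $t\in[b,1]$ be a power of $1/2$, and take $K=n^{1+2\delta}t$ and $p=\lceil3\sqrt{Ka}\rceil$. Markov's inequality gives $P(\Sigma_{\lfloor nt\rfloor}>K)\le n^{-2\delta+o(1)}$. By \eqref{eq:count},
\[
P\big(\mathcal M_p(0,n^{-2})\ge1\big)\le(e^2Ka/p^2)^p\le(e^2/9)^p .
\]
Here $Ka\ge nab\ge n^{1/4}$, and there are $O(\log n)$ values of $t$. So w.h.p., for all these $t$, every increasing subsequence in the first set has at most $3n^\delta\sqrt{nat}$ terms. Rounding a general $t$ up to a power of $1/2$ costs a factor of at most $\sqrt2$.

For the second set, use the interval $[1-a,1-n^{-2}]$ in place of $[n^{-2},a]$, and start the sums $\Sigma_j$ at the first index of the time window. The argument is otherwise the same.
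\end{proof}

\end{document}
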